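\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,total={6.5in,9in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathcal C}
\newcommand{\Sm}{\mathcal S}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\title{Smooth approximation of non-anticipative functionals\\ and path-dependent PDEs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that differentiable non-anticipative functionals can be approximated by infinitely differentiable ones, together with their horizontal and vertical derivatives, uniformly on the whole space of stopped paths. No compactness is used, and the corresponding statement for Fr\'echet derivatives is false. The approximants are built from \emph{locally Markovian} functionals, which near each stopped path are ordinary smooth functions of time and of the current position. They may be chosen in a Denjoy--Carleman class if and only if that class is not quasi-analytic.

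The proof rests on a stable form of the representation theorem for controlled families: coefficients which are approximately compatible at a single scale are close to the vertical derivatives of a smooth functional.

As an application, we show that viscosity solutions of path-dependent PDEs defined by one-sided Taylor expansions coincide with those defined by test functionals. We then prove existence and uniqueness for fully nonlinear degenerate equations whose data are continuous in the supremum norm, under the Crandall--Ishii--Lions structure condition and without convexity.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{non-anticipative functional calculus} \cite{Dupire,CF} differentiates a functional $F(t,X)$ of a stopped path in two ways: horizontally, by letting time run, and vertically, by moving the endpoint $X(t)$. These derivatives appear in the functional It\^o formula and in path-dependent PDEs. They also provide the coefficients of controlled expansions in the sense of Gubinelli \cite{Gub,AC17,Bielert}, and hence a theory of path-dependent rough differential equations \cite{Ananova,GaoLi}. Ananova and Cont \cite{AC26} recently proved a converse: if a family of functionals satisfies controlled expansions which are compatible across all controls, then its members are the vertical derivatives of a single functional.

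This leaves two basic questions open. How large is the class of smooth functionals, and what does a differentiable functional look like? In finite dimension, mollification answers both. On path space the obvious substitutes fail. Averaging over the endpoint destroys horizontal continuity, already for the running maximum. Fr\'echet-smooth functionals are too few, since $C([0,T])$ carries no Fr\'echet-differentiable bump function \cite{Kurzweil,BF}.

Two kinds of partial answers are available. Cylindrical functionals give pointwise approximations \cite{CR}, and linear functions of the signature give approximations, with derivatives, on compact sets \cite{CGP}. Particular functionals have been smoothed by hand, notably the running maximum \cite{Dupire} and powers of the supremum norm \cite{Zhou}. Since path space is neither locally compact nor separable, these results give no uniform approximation of a general functional on any ball.

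Our main result gives uniform approximation on the whole space, at every order. Call a smooth functional \emph{locally Markovian} if, as long as time and position change by less than some fixed $\delta>0$, it is an ordinary smooth function of $(t,X(t))$. This function may depend on the earlier history. We prove that if $F,\nabla F,\dots,\nabla^pF$ are bounded and uniformly continuous, then there are locally Markovian $F_n$ with
\[
\sum_{j=0}^p\ \sup_{(t,X)}\big|\nabla^jF_n(t,X)-\nabla^jF(t,X)\big|\longrightarrow0 .
\]
If time integrals are allowed as well, all mixed horizontal and vertical derivatives up to a given order can be approximated simultaneously. Thus the functional calculus is the completion of finite-dimensional calculus with frozen parameters. The statement is new already for $p=0$, where it says that every bounded uniformly continuous functional is a uniform limit of smooth ones.

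\subsection{Overview}

The proof passes through compatible families, in two steps.

The first step is a stability theorem (Theorem~\ref{thm:stability}). Suppose that a family of coefficients satisfies Taylor estimates, up to an error, over every stretch of path which stays in a box of one fixed size. We construct a smooth functional whose vertical derivatives are close to these coefficients. As in Whitney's extension theorem \cite{Whitney}, polynomials attached to the boxes of a grid are glued by a partition of unity. The difficulty is that their coefficients must depend continuously on the past and yet stay frozen while the path is in the box. Values sampled at entrance times are frozen but discontinuous. We obtain both properties from the play operator of hysteresis theory \cite{KP}, with a width that depends on the position.

The second step is needed because the derivatives of a differentiable functional need not satisfy such estimates. A path may make arbitrarily many loops inside a box, and their effects accumulate. This is the reason for the loss of regularity in the estimates of \cite{AC17,Bielert,AC26}. We remove the loops by a second play operator, applied to the past of the path but not to its endpoint (Proposition~\ref{prop:filter}).

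The approximation theorem (Theorem~\ref{thm:main}) follows. It yields smooth bump functionals and a smooth variational principle. It has a precise limit: quasi-analytic functionals cannot detect a brief excursion, so they cannot approximate the running supremum (Theorem~\ref{thm:DC}).

We apply these results to the path-dependent PDE
\begin{equation}\label{eq:PPDE}
Du+H(t,X,\nabla u,\nabla^2u)=0,\qquad u(T,\cdot)=g .
\end{equation}
Theorem~\ref{thm:equiv} is a one-sided counterpart of the representation theorem of \cite{AC26}: one-sided Taylor expansions and test functionals define the same viscosity solutions. Theorem~\ref{thm:wellposed} proves existence and uniqueness.

Viscosity solutions of \eqref{eq:PPDE} were proposed by Peng \cite{Peng}. The earlier well-posedness theorems known to us require nondegeneracy \cite{ETZ}, continuity in an $L^p$ norm of the path \cite{RTZ}, a notion of solution built on path-frozen approximations \cite{EZ}, or a control-theoretic form of $H$ \cite{CR,CGRR,Zhou}. Here $H$ may be non-convex and degenerate, and the diffusion coefficient may depend on the path. Continuity is measured in the supremum norm.

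\subsection{Outline}
Section~\ref{sec:prelim} fixes the notation and recalls the play operator. Section~\ref{sec:compatible} contains the two steps just described. Section~\ref{sec:approx} proves the approximation theorem and its consequences. Section~\ref{sec:ppde} treats path-dependent PDEs, and Section~\ref{sec:discussion} discusses what remains open.

\section{Notations and preliminary results}\label{sec:prelim}

\subsection{Stopped paths and derivatives}

Fix $T<\infty$ and $d\ge1$. For a c\`adl\`ag path $X$ in $\R^d$, write $X_t=X(\cdot\wedge t)$. Let $\Lambda$ be the space of stopped paths $(t,X)=(t,X_t)$ with $0\le t<T$, with the metric
\[
d_\infty\big((t,X),(s,Y)\big)=|t-s|+\|X_t-Y_s\|_\infty .
\]
A \emph{functional} is a map $F:\Lambda\to\R$, and $\|F\|=\sup_\Lambda|F|$.

For $y\in\R^d$, let $X_t^{[y]}$ be the path equal to $X$ on $[0,t)$ and to $y$ from time $t$ on. The \emph{vertical derivatives} $\partial_iF(t,X)$ are the partial derivatives at $y=X(t)$ of the \emph{fibre function} $y\mapsto F(t,X_t^{[y]})$. We write $\nabla=(\partial_1,\dots,\partial_d)$, and $\partial^\beta$ for a multi-index $\beta$. The \emph{horizontal derivative} $DF(t,X)$ is the right derivative at $h=0$ of $h\mapsto F(t+h,X_t)$.

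The operators $D$ and $\partial_i$ do not commute. A \emph{word} $w$ is a finite composition of them, and $|w|$ is its length. We call $F$ \emph{horizontally Lipschitz} with constant $L$ if $|F(t+h,X_t)-F(t,X)|\le Lh$. This holds with $L=\|DF\|$ when $F$ and $DF$ are continuous.

\subsection{Regularity classes}

We use three scales of spaces.
\begin{itemize}
\item $\C^{0,p}$ consists of the $F$ for which $\partial^\beta F$ exists and is bounded and uniformly continuous for all $|\beta|\le p$.
\item $\C^{1,p}$ consists of the $F\in\C^{0,p}$ for which $DF$ also has these properties.
\item $\C^N$ consists of the $F$ for which $wF$ has these properties for all words with $|w|\le N$.
\end{itemize}
Each is a Banach space under the sum of the supremum norms of the derivatives involved. A functional is \emph{smooth}, written $F\in\Sm$, if $wF$ exists and is bounded and $d_\infty$-Lipschitz for every word $w$, including the empty one.

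We say that $(t,Y)$ \emph{follows} $(s,X)$ if $t\ge s$ and $Y=X$ on $[0,s)$. This includes vertical perturbations of $(s,X)$.

\begin{definition}[Locally Markovian functionals]\label{def:LM}
A functional $F\in\Sm$ is \emph{locally Markovian with radius $\delta>0$} if for each $(s,X)$ there is $f\in C^\infty(\R\times\R^d)$ such that
\[
F(t,Y)=f(t,Y(t))
\]
whenever $(t,Y)$ follows $(s,X)$, $t<s+\delta$ and $\sup_{u\in[s,t]}|Y(u)-X(s)|<\delta$. We write $\M$ for the space of functionals which are locally Markovian with some radius.
\end{definition}

At such points $(t,Y)$, each $wF$ equals the corresponding partial derivative of $f$. The space $\M$ is stable under sums, products and composition with smooth functions.

\subsection{The play operator}

For locally bounded functions $\ell\le r$ on $[0,T)$, set
\[
\Pi(\ell,r)(t)=\sup_{s\le t}\ \min\Big\{\ell(s),\ \inf_{[s,t]}r\Big\}.
\]
This is the play operator between the barriers $\ell$ and $r$ \cite{KP}. Formulae of this type for the two-sided Skorokhod map are due to \cite{KLRS,BKR}.

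\begin{lemma}\label{lem:play}
Write $\Pi=\Pi(\ell,r)$.
\begin{enumerate}
\item[(a)] We have $\ell\le\Pi\le r$. Changing $\ell$ and $r$ by at most $\eps$ on $[0,t]$ changes $\Pi(t)$ by at most $\eps$.
\item[(b)] If $t<t'$ and $a:=\sup_{(t,t']}\ell\le b:=\inf_{(t,t']}r$, then $\Pi(t')$ is the point of $[a,b]$ nearest to $\Pi(t)$.
\item[(c)] If $\sigma\le t$ and $\ell(\sigma)=r(\sigma)$, then $\inf_{[\sigma,t]}r\le\Pi(t)\le\sup_{[\sigma,t]}\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is immediate. In (b), the terms $s\le t$ in the formula for $\Pi(t')$ contribute $\min\{\Pi(t),b\}$, and the terms $s>t$ contribute $a$. In (c), the term $s=\sigma$ gives the lower bound. The terms $s\le\sigma$ are at most $r(\sigma)=\ell(\sigma)$, and each other term is at most $\ell(s)$.
\end{proof}

\section{From compatible families to smooth functionals}\label{sec:compatible}

Let $(G_\beta)_{|\beta|\le p}$ be a family of functionals. Its Taylor polynomial at $(s,X)$ is
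\[
P_{s,X}(y)=\sum_{|\beta|\le p}G_\beta(s,X)\,\frac{(y-X(s))^\beta}{\beta!}.
\]
In this section, constants $C$ depend only on $d$ and $p$, and cubes have sides parallel to the axes.

\begin{definition}[Compatibility at one scale]\label{def:compatible}
Let $\eta,\tau,e>0$. A pair $(s,X),(t,Y)$ is \emph{close} if $(t,Y)$ follows $(s,X)$, $t\le s+6\tau$, and $\{X(s)\}\cup Y([s,t])$ lies in a closed cube of side $6\eta$. The family is \emph{$e$-compatible at scale $(\eta,\tau)$} if, for all close pairs and all $|\beta|\le p$,
\begin{equation}\label{eq:compat}
\big|G_\beta(t,Y)-\partial^\beta P_{s,X}(Y(t))\big|\le e\,\eta^{-|\beta|}.
\end{equation}
\end{definition}

The left side of \eqref{eq:compat} is the remainder of the controlled expansions in \cite{AC26}. Here it is required to be small at one scale only, but along all paths.

\subsection{Stability of the representation}

\begin{theorem}[Stability theorem]\label{thm:stability}
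Let $(G_\beta)_{|\beta|\le p}$ be $e$-compatible at scale $(\eta,\tau)$. Assume that the $G_\beta$ are bounded, and uniformly continuous in $X$ uniformly in $t$. Then there is $G\in\M$, with radius $\min(\eta,\tau)/2$, such that
\begin{equation}\label{eq:stab1}
\|\partial^\beta G-G_\beta\|\le Ce\,\eta^{-|\beta|},\qquad|\beta|\le p .
\end{equation}
If a word $w$ has $a$ horizontal and $b$ vertical letters, with $a\ge1$ or $b>p$, then
\begin{equation}\label{eq:stab2}
\|wG\|\le C_w\,e\,\tau^{-a}\eta^{-b},
\end{equation}
where $C_w$ depends only on $w,d,p$.
\end{theorem}

\begin{proof}
For large $L$, the inf-convolution $\inf_Y\{G_\beta(t,Y)+L\|X_t-Y_t\|_\infty\}$ is within $e\eta^{-|\beta|}$ of $G_\beta(t,X)$. After replacing $e$ by $Ce$, we may therefore assume that the $G_\beta$ are Lipschitz in $X$, uniformly in $t$.

\emph{Step 1: boxes.} Let $(t_\alpha,y_\alpha)$ enumerate $\tau\mathbb Z\times\eta\mathbb Z^d$, and put
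\[
\rho_\alpha(t,y)=\max\big\{|t-t_\alpha|/\tau,\ \max_i|y^i-y^i_\alpha|/\eta\big\},\qquad
\kappa_\alpha=\min\{1,(3-\rho_\alpha)^+\}.
\]
Thus $\kappa_\alpha=1$ on $\{\rho_\alpha\le2\}$ and $\kappa_\alpha=0$ on $\{\rho_\alpha\ge3\}$. Fix $\chi\in C^\infty(\R)$, non-negative and supported in $[-1,1]$, with $\sum_{k\in\mathbb Z}\chi(\cdot-k)=1$. The functions
\[
\chi_\alpha(t,y)=\chi\big((t-t_\alpha)/\tau\big)\prod_i\chi\big((y^i-y_\alpha^i)/\eta\big)
\]
form a partition of unity with bounded overlap, and $\chi_\alpha$ is supported in $\{\rho_\alpha\le1\}$.

\emph{Step 2: frozen coefficients.} Fix $\alpha$, $\beta$ and a path $X$, and write $e'=e\eta^{-|\beta|}$. Set
\[
f(t)=G_\beta\big(t,X_t^{[y_\alpha]}\big),\qquad k(t)=\kappa_\alpha(t,X(t-))\quad(t>0),\qquad k(0)=0,
\]
and define
\[
Z^\beta_\alpha(t,X)=\Pi\big(f-2e'k,\ f+2e'k\big)(t).
\]
This quantity depends only on the restriction of $X$ to $[0,t)$. By Lemma~\ref{lem:play}(a), it is bounded and Lipschitz in $X$, uniformly in $t$ and $\alpha$. We claim that
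\begin{gather}
|Z_\alpha^\beta(t,X)-f(t)|\le e',\label{eq:track}\\
Z_\alpha^\beta(t,X)=Z_\alpha^\beta(s,X)\quad\text{if }\rho_\alpha(u,X(u))\le2\text{ for all }u\in[s,t).\label{eq:frozen}
\end{gather}

First suppose that $\rho_\alpha(u,X(u))\le3$ for $u\in[s,t)$. Then $(s,X_s^{[y_\alpha]})$ and $(t,X_t^{[y_\alpha]})$ form a close pair with the same endpoint. So \eqref{eq:compat} gives
\begin{equation}\label{eq:osc}
|f(t)-f(s)|\le e'.
\end{equation}

Let $\sigma=\sup\{u\le t:k(u)=0\}$. Since $k$ is left-continuous, $k(\sigma)=0$. Since $k>0$ on $(\sigma,t]$ and $X$ is right-continuous, $\rho_\alpha(u,X(u))\le3$ on $[\sigma,t)$. By \eqref{eq:osc}, $|f-f(t)|\le e'$ on $[\sigma,t]$. Lemma~\ref{lem:play}(c) places $Z_\alpha^\beta(t,X)$ between the infimum and the supremum of $f$ on $[\sigma,t]$. This proves \eqref{eq:track}.

Under the hypothesis of \eqref{eq:frozen}, $k=1$ on $(s,t]$. By \eqref{eq:track} and \eqref{eq:osc}, $Z_\alpha^\beta(s,X)$ lies in $[f(u)-2e',f(u)+2e']$ for every $u\in(s,t]$. Lemma~\ref{lem:play}(b) now gives \eqref{eq:frozen}.

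\emph{Step 3: gluing.} Define
\[
P^\alpha_{t,X}(y)=\sum_{|\beta|\le p}Z_\alpha^\beta(t,X)\frac{(y-y_\alpha)^\beta}{\beta!},\qquad
G(t,X)=\sum_\alpha\chi_\alpha(t,X(t))\,P^\alpha_{t,X}(X(t)).
\]
Let $(t,Y)$ follow $(s,X)$ as in Definition~\ref{def:LM}, with $\delta=\min(\eta,\tau)/2$. If $(t,Y(t))\in\operatorname{supp}\chi_\alpha$, then $\rho_\alpha(u,Y(u))\le2$ on $[s,t]$. Hence $Z_\alpha^\beta(t,Y)=Z_\alpha^\beta(s,Y)=Z_\alpha^\beta(s,X)$, and
\[
G(t,Y)=g(t,Y(t)),\qquad\text{where}\quad g(t,y)=\sum_\alpha\chi_\alpha(t,y)P^\alpha_{s,X}(y).
\]
Consequently every $wG$ exists, and is computed by differentiating with the $Z_\alpha^\beta$ held constant. It is a sum, with boundedly many non-zero terms, of products of a $Z_\alpha^\beta$ and a smooth function of $(t,X(t))$ with uniform bounds. So $wG$ is bounded and Lipschitz in $X$. It is horizontally Lipschitz because $DwG$ is bounded. Thus $G\in\M$.

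\emph{Step 4: estimates.} Fix $(s,X)$ and $\alpha$ with $\rho_\alpha(s,X(s))\le1$. The pair $(s,X)$, $(s,X_s^{[y_\alpha]})$ is close, so \eqref{eq:compat} and \eqref{eq:track} give
\[
\big|\partial^\beta(P^\alpha_{s,X}-P_{s,X})(y_\alpha)\big|\le2e\eta^{-|\beta|},\qquad|\beta|\le p .
\]
The same bound then holds at $X(s)$, up to a constant factor. Now
\[
g-P_{s,X}=\sum_\alpha\chi_\alpha\,(P^\alpha_{s,X}-P_{s,X}).
\]
By Leibniz' rule, a derivative of this function of order $a$ in time and $b$ in space is at most $C_we\tau^{-a}\eta^{-b}$ at $(s,X(s))$. This is \eqref{eq:stab1} and \eqref{eq:stab2}.
\end{proof}

\subsection{Differentiable functionals as compatible families}

For a c\`adl\`ag path $X$, define the \emph{filtered path} $\Phi X$ by
\[
(\Phi X)^i=\Pi(X^i-3\eta,\ X^i+3\eta).
\]
By Lemma~\ref{lem:play}(a), $\Phi$ is non-anticipative and Lipschitz for the supremum norm, and $|(\Phi X)^i-X^i|\le3\eta$.

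Suppose that $X^i$ oscillates by at most $6\eta$ on $[s,t]$. By Lemma~\ref{lem:play}(b), for $u\in(s,t]$ the value $(\Phi X)^i(u)$ is the projection of $(\Phi X)^i(s)$ on an interval which decreases as $u$ increases. So $(\Phi X)^i$ is \emph{monotone} on $[s,t]$. The same description shows that $\Phi X$ is c\`adl\`ag. The use of the play operator to approximate a path by one of small variation is classical; see \cite{Loch}.

\begin{proposition}[Filtering]\label{prop:filter}
Let $F\in\C^{0,p}$, and let $m$ be a common modulus of continuity of the $\partial^\beta F$, $|\beta|\le p$, with $m>0$ on $(0,\infty)$. For $0<\tau\le\eta\le1$, set
\[
G_\beta(t,X)=\partial^\beta F\big(t,(\Phi X)_t^{[X(t)]}\big).
\]
Then $\|G_\beta-\partial^\beta F\|\le m(C\eta)$. For every integer $n\ge1$, the family is $e$-compatible at scale $(\eta,\tau)$ with
\begin{equation}\label{eq:e1}
e=C\big(\eta^pm(C\eta)+m(C\eta/n)+n\,m(6\tau)\big).
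\end{equation}
If $\partial^\beta F$ is horizontally Lipschitz with constant $L_j$ whenever $|\beta|=j<p$, one may take
\begin{equation}\label{eq:e2}
e=C\Big(\eta^pm(C\eta)+\tau\sum_{j<p}L_j\eta^j\Big).
\end{equation}
\end{proposition}

\begin{proof}
The first assertion is clear. Let $(s,X),(t,Y)$ be a close pair, and put $\xi=(\Phi X)_s^{[X(s)]}$ and $\zeta=(\Phi Y)_t^{[Y(t)]}$. Then $(t,\zeta)$ follows $(s,\xi)$. The coordinates of $\Phi Y$ are monotone on $[s,t]$, and lie within $3\eta$ of those of $Y$. Hence
\[
|\zeta(s)-\xi(s)|+\operatorname{Var}(\zeta;[s,t])\le V:=C\eta .
\]

As in \cite{AC26}, we pass to a step path and separate horizontal from vertical increments. Put $t_0=s$ and
\[
t_{i+1}=t\wedge\inf\{u>t_i:|\zeta(u)-\zeta(t_i)|\ge V/n\}.
\]
This reaches $t$ in at most $n+1$ steps. Let $\zeta^n$ equal $\zeta(t_i)$ on $[t_i,t_{i+1})$, and equal $\zeta$ on $[0,s)$ and at $t$. Then $\|\zeta^n-\zeta\|_\infty\le V/n$.

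One passes from $(s,\xi)$ to $(t,\zeta^n)$ along a route in $\Lambda$ made of vertical segments, of total length at most $V$, and at most $n+1$ horizontal segments, of total length at most $6\tau$. The whole route lies within distance $C\eta$ of $(s,\xi)$.

The polynomial $P_{s,X}$ is the Taylor polynomial of the fibre function of $F$ at $(s,\xi)$. Let $\widetilde F(u,Z)=F(u,Z)-P_{s,X}(Z(u))$. Then $\partial^\beta\widetilde F(s,\xi)=0$ for $|\beta|\le p$, and the left side of \eqref{eq:compat} equals $|\partial^\beta\widetilde F(t,\zeta)|$.

Let $x_j$ be the supremum of $\max_{|\beta|=j}|\partial^\beta\widetilde F|$ along the route. Let $h_j$ be the maximum over $|\beta|=j$ of the sum of the oscillations of $\partial^\beta F$ on the horizontal segments. The derivatives of order $p$ of $P_{s,X}$ are constant, so $x_p\le m(C\eta)$. The mean value theorem on the vertical segments gives
\[
x_j\le C\eta\,x_{j+1}+h_j,\qquad j<p .
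\]
Therefore
\[
\eta^jx_j\le C\Big(\eta^pm(C\eta)+\sum_{i<p}\eta^ih_i\Big),\qquad j\le p .
\]
Replacing $\zeta^n$ by $\zeta$ costs at most $m(V/n)$. In general $h_i\le(n+1)m(6\tau)$, which gives \eqref{eq:e1}. In the Lipschitz case $h_i\le6L_i\tau$, and letting $n\to\infty$ gives \eqref{eq:e2}.
\end{proof}

\section{Smooth approximation}\label{sec:approx}

\subsection{The approximation theorem}

\begin{theorem}[Approximation theorem]\label{thm:main}
\leavevmode
\begin{enumerate}
\item[(i)] For every $p\ge0$, $\M$ is dense in $\C^{0,p}$.
\item[(ii)] For every $N\ge0$, $\Sm$ is dense in $\C^N$.
\item[(iii)] Let $p\ge1$ and $F\in\C^{1,p}$. Assume that $\partial^\beta F$ is horizontally Lipschitz for $1\le|\beta|\le p-1$. Then $F$ is a limit in $\C^{1,p}$ of functionals
\begin{equation}\label{eq:approximant}
G(t,X)+\int_0^tE(u,X)\,du,\qquad G,E\in\M .
\end{equation}
\end{enumerate}
\end{theorem}

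\begin{proof}
(i) Given $\eta$, choose $n$ large and then $\tau$ small in \eqref{eq:e1}, so that $e=o(\eta^p)$ as $\eta\to0$. The family of Proposition~\ref{prop:filter} satisfies the hypotheses of Theorem~\ref{thm:stability}. The resulting $G\in\M$ satisfies, for $|\beta|\le p$,
\[
\|\partial^\beta G-\partial^\beta F\|\le Ce\eta^{-|\beta|}+m(C\eta)\longrightarrow0 .
\]

(iii) Put $R(t,X)=F(t,X)-\int_0^tDF(u,X)\,du$. Then $DR=0$ and $\partial^\beta R=\partial^\beta F$ for $\beta\ne0$. Apply \eqref{eq:e2} to $R$, with $L_0=0$ and $\tau=\eta^p$. This gives $e=o(\eta^p)=o(\tau)$. By \eqref{eq:stab1} and \eqref{eq:stab2}, $G\to R$ in $\C^{0,p}$ and $\|DG\|\le Ce/\tau\to0$. Finally, use (i) to choose $E\in\M$ uniformly close to $DF$.

(ii) We argue by induction on $N$; the case $N=0$ is contained in (i). For $E\in\C^0$ and $k\in C_c^\infty(\R^d)$, set
\[
I_kE(t,X)=\int_0^tE(u,X)\,k\big(X(t)-X(u)\big)\,du .
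\]
Integrals of this form appear in Bielert's Taylor formula \cite{Bielert}. The functional $I_kE$ belongs to $\C^0$, and
\begin{equation}\label{eq:Ik}
\partial_iI_kE=I_{\partial_ik}E,\qquad DI_kE=k(0)E .
\end{equation}
In particular, $I_kE\in\Sm$ if $E\in\Sm$.

Let $F\in\C^N$ with $N\ge1$. For $|\beta|\le N-1$, put $E_\beta=D\partial^\beta F\in\C^{N-1-|\beta|}$, and choose $k_\beta\in C_c^\infty(\R^d)$ equal to $z^\beta/\beta!$ near $0$. Define
\[
A=\sum_{|\beta|\le N-1}I_{k_\beta}E_\beta .
\]
By \eqref{eq:Ik}, $D\partial^\beta A=E_\beta$ for $|\beta|\le N-1$.

Every word of length at most $N$ is either purely vertical or of the form $w'D\partial^\beta$ with $|w'|\le N-1-|\beta|$. It follows that $A\in\C^N$, and that $A$ depends continuously in $\C^N$ on the $E_\beta\in\C^{N-1-|\beta|}$. By the induction hypothesis, $A$ lies in the closure of $\Sm$.

The remainder $R=F-A$ satisfies $D\partial^\beta R=0$ for $|\beta|\le N-1$. So $wR=0$ for every word of length at most $N$ which contains $D$. Apply \eqref{eq:e2} to $R$, with $p=N$, $\tau=\eta$ and all $L_j=0$. Then $e=o(\eta^N)$, and Theorem~\ref{thm:stability} gives $G\in\M$ with $\|wG-wR\|\to0$ for all $|w|\le N$.
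\end{proof}

\begin{remark}
The time integrals are necessary in (ii). The operators $D$ and $\partial_i$ commute on $\M$. They do not commute on $\int_0^t\sin X^1(u)\,du$, which therefore lies outside the closure of $\M$ in $\C^2$.
\end{remark}

\begin{remark}[Controlled paths]
Let $G\in\M$ and let $X$ be any $\gamma$-H\"older path. On short intervals, $G(\cdot,X)$ is an ordinary smooth function of $(t,X(t))$. So the expansion of $\nabla^jG$ up to level $p$ has remainder $O(|t-s|+|t-s|^{(p+1-j)\gamma})$. By Theorem~\ref{thm:main}(i), the loss of regularity in \cite{AC17,Bielert,AC26} is absent on a dense class of functionals, at every order and for every $\gamma$.
\end{remark}

\subsection{Lipschitz functionals and a variational principle}

\begin{corollary}[Approximation with bounds]\label{cor:lip}
Let $F$ be bounded and $L$-Lipschitz, and let $\delta>0$. There is $G\in\M$, with radius $\delta/2$, which is $CL$-Lipschitz and satisfies
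\[
\|G-F\|\le CL\delta,\qquad\|wG\|\le C_wL\,\delta^{1-|w|}\quad(|w|\ge1).
\]
The constants depend only on $d$ and $w$.
\end{corollary}

\begin{proof}
We may assume $L>0$. With $p=0$, the functional $F$ itself is $CL\delta$-compatible at scale $(\delta,\delta)$, and no inf-convolution is needed. Theorem~\ref{thm:stability} gives everything except the Lipschitz bound in $X$.

The $Z_\alpha=Z_\alpha^0$ are $CL$-Lipschitz in $X$. If $\|X_t-Y_t\|_\infty\le\delta$, write
\begin{align*}
G(t,X)-G(t,Y)={}&\sum_\alpha\chi_\alpha(t,X(t))\big(Z_\alpha(t,X)-Z_\alpha(t,Y)\big)\\
&+\sum_\alpha\big(\chi_\alpha(t,X(t))-\chi_\alpha(t,Y(t))\big)\big(Z_\alpha(t,Y)-F(t,Y)\big).
\end{align*}
By \eqref{eq:track}, the last factor is at most $CL\delta$ in every non-zero term. So both sums are at most $CL\|X_t-Y_t\|_\infty$. For larger distances, use $\|G-F\|\le CL\delta$.
\end{proof}

\begin{corollary}[Bump functionals]\label{cor:bump}
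For every non-empty $A\subset\Lambda$ and $r\in(0,1)$, there is $b\in\M$ with values in $[0,1]$, equal to $1$ on $A$ and to $0$ at distance at least $r$ from $A$. Its radius and the bounds on its derivatives depend only on $r$ and $d$.

Consequently, every continuous functional is a uniform limit of functionals which coincide, in a neighbourhood of each point of $\Lambda$, with an element of $\M$.
\end{corollary}

\begin{proof}
Approximate $1\wedge d_\infty(\cdot,A)$ within $r/4$ by Corollary~\ref{cor:lip}, and compose with a cutoff function.

Now let $F$ be continuous and $\eps>0$. For $c\in\mathbb Q$ and $k\ge2$, consider the set of points $z$ such that $|F-c|<\eps$ on the ball of radius $2/k$ around $z$. The interiors of these countably many sets cover $\Lambda$. Enumerate the non-empty ones, with values $c_n$ and bump functionals $b_n$ for $r=1/k$. The functionals $b_n\prod_{j<n}(1-b_j)$ form a locally finite partition of unity, and $\sum_nc_nb_n\prod_{j<n}(1-b_j)$ is within $\eps$ of $F$.
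\end{proof}

Let $W\subset\Lambda$ be the set of continuous stopped paths. A \emph{continuation} of $z=(t,X)\in W$ is a point $(s,Y)\in W$ with $s\ge t$ and $Y=X$ on $[0,t]$. For a continuation, write
\[
h=s-t,\qquad\Delta=Y(s)-X(t),\qquad\rho=\sup_{u\in[t,s]}|Y(u)-X(t)| .
\]
We say that $F\in\C^{1,2}$ \emph{has Taylor expansions} if, for every $z\in W$,
\begin{equation}\label{eq:taylor}
F(s,Y)=F(z)+DF(z)h+\nabla F(z)\cdot\Delta+\tfrac12\nabla^2F(z)\Delta\cdot\Delta+o(h+\rho^2)
\end{equation}
as $h+\rho\to0$. The functionals \eqref{eq:approximant} have this property.

\begin{corollary}[Smooth variational principle]\label{cor:VP}
Let $K\subset W$ be non-empty and complete, let $f:K\to\R$ be bounded and continuous, and let $\eps>0$. There is $g\in\C^3$ which has Taylor expansions, satisfies $\|g\|_{\C^3}\le\eps$, and is such that $f-g$ attains its maximum on $K$.
\end{corollary}

\begin{proof}
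We follow the Baire argument of Deville, Godefroy and Zizler \cite{DGZ}. Let $[g]$ be the supremum, over all $z$ and all continuations, of the absolute value of the remainder in \eqref{eq:taylor} divided by $h+\rho^2$. For $g\in\M$, this is bounded in terms of $\|g\|_{\C^3}$ and the radius. Let $\mathcal Y$ be the closure of $\M$ in the Banach space of those $g\in\C^3$ for which the norm $\|g\|_{\C^3}+[g]$ is finite. Every element of $\mathcal Y$ has Taylor expansions.

For $n\ge2$, let $O_n$ be the set of $g\in\mathcal Y$ such that, for some $z\in K$,
\[
(f-g)(z)>\sup\{(f-g)(z'):z'\in K,\ d_\infty(z,z')\ge1/n\}.
\]
This set is open. To see that it is dense, take $g\in\mathcal Y$ and $\theta>0$. Let $z$ maximize $f-g$ up to $\theta/2$, and let $b$ be the bump functional for $A=\{z\}$ and $r=1/n$. Then $g-\theta b\in O_n$, and the norm of $b$ in $\mathcal Y$ is bounded independently of $z$.

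So $\bigcap_nO_n$ is dense in $\mathcal Y$. For $g$ in this intersection, maximizing sequences of $f-g$ are Cauchy, and the maximum is attained.
\end{proof}

\subsection{The quasi-analytic obstruction}

Let $(M_k)$ be a positive log-convex sequence with $M_0=1$. Let $\Sm_M$ be the class of $F\in\Sm$ such that, for some $C$, $\|wF\|\le C^{|w|+1}M_{|w|}$ for all words $w$.

We use the Denjoy--Carleman theorem \cite[Section 1.3]{Hor} for functions on $\R$ with such bounds. If $\sum_kM_k/M_{k+1}=\infty$, each of them is determined by its derivatives at one point. Otherwise, the class contains non-zero, non-negative functions with arbitrarily small support.

\begin{theorem}[Denjoy--Carleman dichotomy]\label{thm:DC}
If $\sum_kM_k/M_{k+1}<\infty$, then $\Sm_M\cap\M$ is dense in $\C^{0,p}$ for every $p$. If $\sum_kM_k/M_{k+1}=\infty$, the Lipschitz functional $F_*(t,X)=1\wedge\|X_t\|_\infty$ is at distance at least $1/2$ from $\Sm_M$.
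\end{theorem}

\begin{proof}
In the first case, take for $\chi$ the convolution of $\mathbf 1_{[-1/2,1/2]}$ with a probability density of class $(M_k)$ supported in $[-1/2,1/2]$. By Leibniz' rule, the functional constructed in Theorem~\ref{thm:stability} then belongs to $\Sm_M$.

In the second case, let $G\in\Sm_M$. Fix $s\in(0,T)$, let $v$ be the first basis vector, and put $X=v\mathbf 1_{[s,T)}$. For small $h\ge0$, let
\[
g_h(x)=G\big(s+h,X_{s+h}^{[xv]}\big),\qquad x\in\R .
\]
These functions satisfy the same quasi-analytic bounds. As $h\downarrow0$,
\[
g_h^{(k)}(1)=\partial_1^kG(s+h,X_s)\longrightarrow g_0^{(k)}(1)\qquad\text{for every }k .
\]
By the Arzel\`a--Ascoli theorem and quasi-analyticity, $g_h\to g_0$ pointwise. At $x=0$, however, the corresponding values of $F_*$ are $1$ for $h>0$ and $0$ for $h=0$.
\end{proof}

On $\R^d$, Gaussian convolution shows that analytic functions are dense in the bounded uniformly continuous functions. Theorem~\ref{thm:DC} shows that this fails on path space.

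\section{Application to path-dependent PDEs}\label{sec:ppde}

From now on, $W$ denotes the continuous stopped paths with $0\le t\le T$, and the preceding results are used on a horizon larger than $T$. We consider \eqref{eq:PPDE} under the following assumptions, where $A,B$ are symmetric matrices.

\begin{enumerate}
\item[(H1)] For each $R$, the function $H(z,q,A)$ is bounded and uniformly continuous on $W\times\{|q|+|A|\le R\}$. It is non-decreasing in $A$.
\item[(H2)] There is a modulus $\varpi$ such that
\[
H(t,X,q,A)-H(t,X',q,B)\le\varpi(\lambda\delta^2+\delta)
\]
whenever $\lambda\ge1$, $\|X_t-X'_t\|_\infty\le\delta$, $|q|\le\lambda\delta$ and
\begin{equation}\label{eq:matrix}
-\lambda I\le\begin{pmatrix}A&0\\0&-B\end{pmatrix}\le\lambda\begin{pmatrix}I&-I\\-I&I\end{pmatrix}.
\end{equation}
\end{enumerate}
Assumption (H2) is the structure condition (3.14) of \cite{CIL}, with the supremum norm in place of the Euclidean distance. Both assumptions hold, for example, for
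\[
H=\sup_a\inf_b\big\{\tfrac12\operatorname{tr}(\sigma_{ab}\sigma_{ab}^\top A)+\mu_{ab}\cdot q+\ell_{ab}\big\},
\]
if the functionals $\sigma_{ab},\mu_{ab}$ are bounded and Lipschitz, and the $\ell_{ab}$ are bounded and uniformly continuous, uniformly in $(a,b)$.

\subsection{Three notions of solution}

Write $\LL\Psi(z)=D\Psi(z)+H(z,\nabla\Psi(z),\nabla^2\Psi(z))$. A \emph{test functional} is a $\Psi\in\C^{1,2}$ whose gradient is horizontally Lipschitz. A smooth function $\varphi(s,y)$ is identified with the functional $\varphi(s,Y(s))$.

A \emph{cylinder} at $z=(t,X)$ is a set $Q=[t,t_1]\times\mathsf B$, where $t<t_1\le T$ and $\mathsf B$ is compact and convex with $X(t)$ in its interior. Let $K=K(z,Q)$ be the set of continuations $(s,Y)$ of $z$ with $s\le t_1$ and $Y([t,s])\subset\mathsf B$. This is a complete metric space. Let $\partial K$ consist of its elements with $s=t_1$ or $Y(s)\in\partial\mathsf B$. A smooth function $\varphi$ is a \emph{strict supersolution on $K$} if $\sup_K\LL\varphi<0$, and a \emph{strict subsolution on $K$} if $\inf_K\LL\varphi>0$.

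For a bounded function $u:W\to\R$, consider the following properties, each required at every $z=(t,X)$ with $t<T$.
\begin{enumerate}
\item[(J)] \emph{Jets.} We have $a+H(z,q,A)\ge0$ whenever, along the continuations of $z$,
\[
u(s,Y)\le u(z)+ah+q\cdot\Delta+\tfrac12A\Delta\cdot\Delta+o(h+\rho^2).
\]
\item[(T)] \emph{Test functionals.} We have $\LL\Psi(z)\ge0$ whenever $\Psi$ is a test functional and $u-\Psi$ has a local maximum at $z$ among the continuations of $z$.
\item[(M)] \emph{Maximum principle.} We have $(u-\varphi)(z)\le\sup_{\partial K}(u-\varphi)$ whenever $K=K(z,Q)$ and $\varphi$ is a strict supersolution on $K$.
\end{enumerate}

\begin{theorem}[Equivalence of definitions]\label{thm:equiv}
Assume {\rm(H1)}. For bounded continuous $u$, the properties {\rm(J)}, {\rm(T)} and {\rm(M)} are equivalent.
\end{theorem}

In finite dimension, (J) implies (T) by Taylor's formula. Here the definition of a test functional provides no expansion \eqref{eq:taylor}, since a continuation may contain arbitrarily many loops. This is where Theorem~\ref{thm:main} is needed.

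\begin{proof}
(J)$\Rightarrow$(T). Suppose that $u-\Psi$ has a local maximum at $z$ and that $\LL\Psi(z)<0$. Choose a small cylinder such that $z$ maximizes $u-\Psi$ on $K$ and $\sup_K\LL\Psi<0$. The set $\partial K$ is at positive distance from $z$. Subtracting from $\Psi$ a small multiple of a bump functional at $z$, we obtain
\begin{equation}\label{eq:gap}
(u-\Psi)(z)>\sup_{\partial K}(u-\Psi),\qquad\sup_K\LL\Psi<0 .
\end{equation}
By (H1), both inequalities persist under small perturbations of $\Psi$ in $\C^{1,2}$.

By Theorem~\ref{thm:main}(iii), we may therefore assume that $\Psi$ has Taylor expansions. By Corollary~\ref{cor:VP}, we may assume in addition that $u-\Psi$ attains its maximum on $K$, at a point $z'$. By \eqref{eq:gap}, $z'\notin\partial K$, so all sufficiently small continuations of $z'$ lie in $K$. Now (J) applies to the jet of $\Psi$ at $z'$ and gives $\LL\Psi(z')\ge0$. This contradicts \eqref{eq:gap}.

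(T)$\Rightarrow$(M). If (M) fails, then \eqref{eq:gap} holds for $\Psi=\varphi$, which we may take with compact support. Perturb $\Psi$ by Corollary~\ref{cor:VP}. The result is a test functional, and (T) gives the same contradiction at the maximum point.

(M)$\Rightarrow$(J). Suppose that $(a,q,A)$ is as in (J), with $a+H(z,q,A)<0$. Let
\[
\varphi=(a+\eps)h+q\cdot\Delta+\tfrac12A\Delta\cdot\Delta+\eps|\Delta|^2,\qquad Q=[t,t+r^2]\times\overline B(X(t),r).
\]
For small $\eps$ and $r$, the function $\varphi$ is a strict supersolution on $K$. On $\partial K$ we have $u-\varphi\le u(z)-\eps r^2+o(r^2)$. This contradicts (M) for small $r$.
\end{proof}

A bounded function, continuous or not, is called a \emph{subsolution} if it satisfies (M). A function $v$ is a \emph{supersolution} if $-v$ is a subsolution for the nonlinearity $-H(z,-q,-A)$. A \emph{solution} is both.

\subsection{Comparison and existence}

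\begin{theorem}[Well-posedness]\label{thm:wellposed}
Assume {\rm(H1)} and {\rm(H2)}, and let $g$ be bounded and uniformly continuous on $C([0,T],\R^d)$. Then \eqref{eq:PPDE} has exactly one bounded solution. It is uniformly continuous, and is therefore also the unique bounded continuous solution in the sense of {\rm(J)} and in the sense of {\rm(T)}.
\end{theorem}

We begin with two elementary facts. A continuation is \emph{straight} if it is affine on $[t,s]$.

\begin{lemma}\label{lem:elem}
\leavevmode
\begin{enumerate}
\item[(a)] Let $u$ be a subsolution and $r>0$. There is $C_r$ such that, for all $z=(t,X)$ and $t<t_1\le T$,
\[
u(z)\le\sup\{u(t_1,Y):(t_1,Y)\text{ a continuation of $z$ with }\rho\le r\}+C_r(t_1-t).
\]
\item[(b)] Let $\varphi$ be a strict subsolution and $\psi$ a strict supersolution on $K=K(z,Q)$. Then $(\varphi-\psi)(z)$ is at most the supremum of $\varphi-\psi$ over the straight continuations in $\partial K$.
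\end{enumerate}
\end{lemma}

\begin{proof}
(a) Apply (M) on $[t,t_1]\times\overline B(X(t),r)$ to
\[
\varphi(s,y)=2\|u\|\,|y-X(t)|^2/r^2+C_r(t_1-s).
\]
By (H1), this is a strict supersolution for $C_r$ large. On the lateral boundary, $u-\varphi\le-\|u\|$.

(b) Suppose that $\varphi-\psi$ attains its maximum over $Q$ at $(s,y)$, with $s<t_1$ and $y$ interior. At this point $\partial_s\varphi\le\partial_s\psi$, $\nabla\varphi=\nabla\psi$ and $\nabla^2\varphi\le\nabla^2\psi$. Take straight continuations ending at $(s',y)$, and let $s'\downarrow s$. Along them $\limsup(\LL\varphi-\LL\psi)\le0$ by (H1), which contradicts strictness. So the maximum is attained on the top or on the lateral boundary of $Q$. Every such point is a limit of endpoints of straight continuations in $\partial K$.
\end{proof}

\begin{proposition}[Comparison]\label{prop:comparison}
Let $u$ be a subsolution and $v$ a supersolution, with $u(T,\cdot)\le g\le v(T,\cdot)$. Then
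\[
\lim_{\delta\downarrow0}\ \sup\big\{u(t,X)-v(t,X'):t\le T,\ \|X_t-X'_t\|_\infty\le\delta\big\}\le0 .
\]
\end{proposition}

We penalize by a functional that is explicitly Markovian near each pair of paths, which reduces the problem to a finite-dimensional one. Smooth substitutes for the supremum norm, and suprema over paths with a given endpoint, were used for this purpose by Zhou \cite{Zhou}. Freezing the path on small cylinders goes back to \cite{ETZ}.

\begin{proof}
Fix $\beta>0$. Let $S(\delta)$ be the supremum in the statement, with $\beta(T-t)$ subtracted from $u-v$. Suppose that $S_0:=S(0+)>0$. It suffices to derive a contradiction.

\emph{Step 1: penalization.} Fix a smooth function $\vartheta$ with $\vartheta(x)=x$ for $x\ge1/2$ and $1/4\le\vartheta\le1$ on $[0,1]$. Put $f(M,y)=M^2\vartheta(|y|^2/M^2)$. For $|y|\le2M$ we have $|\nabla_yf|\le CM$ and $|\nabla^2_yf|\le C$. For $\alpha\ge1$, set
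\[
M=\alpha^{-1}\vee\|X_t-X'_t\|_\infty,\qquad\phi(t,X,X')=f\big(M,X(t)-X'(t)\big).
\]
Then $M^2/4\le\phi\le M^2$. Let $\Sigma_\alpha$ be the supremum of
\begin{equation}\label{eq:doubled}
u(t,X)-v(t,X')-\alpha\phi(t,X,X')-\beta(T-t).
\end{equation}
We have $\Sigma_\alpha\ge S_0-1/\alpha$. So at any point where \eqref{eq:doubled} is at least $\Sigma_\alpha-1/\alpha$,
\[
\alpha M^2/4\le S(M)-S_0+2/\alpha .
\]
Since $S$ is bounded, $M\to0$, and then $\alpha M^2\to0$, as $\alpha\to\infty$, uniformly over such points.

Apply Lemma~\ref{lem:elem}(a) to $u$ and $-v$ with $t_1=T$, and use the uniform continuity of $g$. It follows that $u(t,X)-v(t,X')<S_0/2$ when $T-t$ and $M$ are small. Hence there is $\varsigma>0$ such that, for large $\alpha$, all the points above satisfy $t\le T-\varsigma$.

Fix a large $\alpha$. Let $0<r<\min\{\varsigma,1/(20\alpha)\}$ and $0<\theta<\min\{1/\alpha,r^4/3\}$. Choose $(\hat t,\hat X,\hat X')$ at which \eqref{eq:doubled} is at least $\Sigma_\alpha-\theta$. Denote the endpoints by $\hat y,\hat y'$, and the corresponding value of $M$ by $\hat M$. Let $K$ and $K'$ be the sets of continuations of $(\hat t,\hat X)$ and $(\hat t,\hat X')$ in the cylinders
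\[
Q=[\hat t,\hat t+r]\times\overline B(\hat y,r),\qquad Q'=[\hat t,\hat t+r]\times\overline B(\hat y',r).
\]
For $(s,Y)\in K$ and $(s,Y')\in K'$, we claim that
\begin{equation}\label{eq:markov}
\phi(s,Y,Y')=f\big(\hat M,Y(s)-Y'(s)\big).
\end{equation}
Indeed, $Y-Y'$ stays within $\hat M/10$ of $\hat y-\hat y'$ on $[\hat t,s]$. If $|\hat y-\hat y'|\le0.9\hat M$, then $M$ does not change. Otherwise $\hat M\le M\le1.1\hat M$ and $|Y(s)-Y'(s)|\ge0.8\hat M\ge M/\sqrt2$. Both sides of \eqref{eq:markov} then equal $|Y(s)-Y'(s)|^2$.

\emph{Step 2: reduction to finite dimension.} On the interior of $Q$, let $U$ be the upper semicontinuous envelope of
\[
(s,y)\mapsto\sup\{u(s,Y):(s,Y)\in K,\ Y(s)=y\}.
\]
Define a lower semicontinuous function $V$ on the interior of $Q'$ in the same way, using $v$, $K'$ and infima. Put
\[
H^+(q,A)=\sup_KH(\cdot,q,A),\qquad H^-(q,A)=\inf_{K'}H(\cdot,q,A).
\]
These are continuous by (H1). In the usual viscosity sense,
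\begin{equation}\label{eq:frozenPDE}
\partial_sU+H^+(\nabla U,\nabla^2U)\ge0,\qquad\partial_sV+H^-(\nabla V,\nabla^2V)\le0 .
\end{equation}

To see this, suppose that $U-\varphi$ has a strict local maximum $0$ at $(s_0,y_0)$, and that $\partial_s\varphi+H^+(\nabla\varphi,\nabla^2\varphi)<0$ there. Take $z_n\in K$, ending at $(s_n,y_n)\to(s_0,y_0)$, with $(u-\varphi)(z_n)\to0$. For a small fixed $r'$, apply (M) at $z_n$ in the cylinder $[s_n,s_0+r']\times\overline B(y_0,r')$. On its top and lateral boundary, $U-\varphi$ is bounded above by a negative constant independent of large $n$. This is a contradiction. The argument for $V$ is symmetric.

Next, for $(s,y)$ and $(s,y')$ in the interiors of $Q$ and $Q'$,
\begin{equation}\label{eq:Theta}
\Theta(s,y,y'):=U(s,y)-V(s,y')-\alpha f(\hat M,y-y')-\beta(T-s)\le\Sigma_\alpha .
\end{equation}
Indeed, choose $(s_n,Y_n)\in K$ and $(s'_n,Y'_n)\in K'$ realizing the two envelopes. By Lemma~\ref{lem:elem}(a), with a small radius $r'$, we can continue both paths to the common time $\max(s_n,s_n')+1/n$. The endpoints move by at most $r'$, and $u-v$ decreases by at most $o(1)$. Use \eqref{eq:markov} and the definition of $\Sigma_\alpha$. Then let $n\to\infty$ and $r'\to0$.

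The same lemma, applied at $(\hat t,\hat X)$ and $(\hat t,\hat X')$, gives interior points arbitrarily close to $(\hat t,\hat y,\hat y')$ at which $\Theta\ge\Sigma_\alpha-\tfrac32\theta$.

\emph{Step 3: the theorem of sums.} For small $\iota>0$, the function
\[
\Theta-|y-\hat y|^4-|y'-\hat y'|^4-(s-\hat t)^2-\frac{\iota}{s-\hat t}
\]
therefore takes a value at least $\Sigma_\alpha-3\theta$. Wherever it does, \eqref{eq:Theta} shows that the four penalties add up to at most $3\theta<r^4$. This confines $(s,y,y')$ to a compact subset of the interior, so the maximum is attained.

We use the parabolic theorem of sums \cite[Theorem 8.3]{CIL}, with time reversed. It concerns a local maximum of $U_1(s,y)-V_1(s,y')-\psi(s,y,y')$, with $U_1$ and $-V_1$ upper semicontinuous and $\psi$ smooth. It assumes that the time components of their superjets are locally bounded below when the other components are bounded. For each $\eps>0$, it provides limiting super- and subjets $(a,\nabla_y\psi,A)$ of $U_1$ and $(b,-\nabla_{y'}\psi,B)$ of $V_1$ such that
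\[
a-b=\partial_s\psi,\qquad-(\eps^{-1}+|\mathcal A|)I\le\operatorname{diag}(A,-B)\le\mathcal A+\eps\mathcal A^2,
\]
where $\mathcal A$ is the spatial Hessian of $\psi$.

Take $U_1=U-|y-\hat y|^4$, $V_1=V+|y'-\hat y'|^4$ and $\eps=1/\alpha$. The bound on the time components follows from \eqref{eq:frozenPDE}. We obtain $a-b\le-\beta+2r$. The common gradient $q=\alpha\nabla_yf$ satisfies $|q|\le C\alpha\hat M$, and \eqref{eq:matrix} holds with $\lambda=C\alpha$.

The quartic terms change the jets by $O(r^2)$. So \eqref{eq:frozenPDE}, (H1) and (H2) give
\[
\beta\le H(\hat t,\hat X,q,A)-H(\hat t,\hat X',q,B)+o(1)\le\varpi(C\alpha\hat M^2+\hat M)+o(1),
\]
where $o(1)\to0$ as $r\to0$ with $\alpha$ fixed. By Step 1, this is impossible for large $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wellposed}]
Uniqueness follows from Proposition~\ref{prop:comparison}. For existence we use Perron's method \cite{Ishii}.

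Let $C>\sup_W|H(\cdot,0,0)|$ and $w^\pm(t)=\pm(\|g\|+C(T-t))$. By Lemma~\ref{lem:elem}(b), $w^-$ is a subsolution and $w^+$ is a supersolution. Property (M) is preserved when terminal values are increased. So there is a subsolution with terminal value $g$.

Let $u$ be the supremum of all subsolutions whose terminal value is $g$. By comparison, $u\le w^+$. Property (M) is preserved under suprema, so $u$ is a subsolution.

Suppose that $u$ is not a supersolution. Then there are $z$, a cylinder $Q=[t,t_1]\times\mathsf B$ and a strict subsolution $\varphi$ on $K=K(z,Q)$ such that, after adding a constant to $\varphi$,
\[
u(z)<\varphi(z),\qquad\varphi\le u\ \text{ on }\partial K .
\]
Let $K^\circ$ be the set of $(s,Y)\in K$ with $s<t_1$ and $Y([t,s])$ in the interior of $\mathsf B$. Put $w=\max(u,\varphi)$ on $K^\circ$, and $w=u$ elsewhere. Then $w(T,\cdot)=g$ and $w(z)>u(z)$. We reach a contradiction by showing that $w$ satisfies (M).

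Let $\psi$ be a strict supersolution on $K_1=K(z_1,Q_1)$. If $w(z_1)=u(z_1)$, the required inequality follows from (M) for $u$. Otherwise $z_1\in K^\circ$ and $w(z_1)=\varphi(z_1)$. Let $\eps>0$. Lemma~\ref{lem:elem}(b), in the cylinder $Q\cap Q_1$ at $z_1$, gives a straight continuation $z_2$ of $z_1$ which lies in $\partial K\cup\partial K_1$ and satisfies
\[
(\varphi-\psi)(z_2)\ge(\varphi-\psi)(z_1)-\eps .
\]
By convexity, $z_2\in K^\circ\cup\partial K$, so $w(z_2)\ge\varphi(z_2)$. If $z_2\in\partial K_1$, it follows that $(\varphi-\psi)(z_2)\le\sup_{\partial K_1}(w-\psi)$. If not, then $z_2\in\partial K$. In that case (M) for $u$, at $z_2$ and in the remaining part of $Q_1$, gives
\[
(\varphi-\psi)(z_2)\le(u-\psi)(z_2)\le\sup_{\partial K_1}(w-\psi).
\]
Letting $\eps\to0$ proves (M) for $w$.

Thus $u$ is a solution. Proposition~\ref{prop:comparison}, with $v=u$, shows that $u$ has a modulus of continuity $m$ in $X$, uniformly in $t$. Lemma~\ref{lem:elem}(a), applied to $u$ and to $-u$, gives
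\[
|u(t+h,X_t)-u(t,X)|\le m(r)+C_rh\qquad\text{for every }r>0 .
\]
So $u$ is uniformly continuous. The last assertion follows from Theorem~\ref{thm:equiv}.
\end{proof}

\section{Discussion}\label{sec:discussion}

The representation theorem of \cite{AC26} is a rigidity statement: a compatible family has no freedom beyond its base functional. Theorem~\ref{thm:main} shows that the base functional, in contrast, is almost unconstrained. Infinite differentiability places no restriction on the shape of a functional up to a uniform error. Moreover, up to an error which is small in the norm of the derivatives, the dependence on the past reduces to time integrals and to parameters which are frozen near the current position. By Theorem~\ref{thm:DC}, this flexibility disappears exactly in the quasi-analytic classes.

Two restrictions should be noted. For $p\ge2$, part (iii) of Theorem~\ref{thm:main} assumes that the intermediate vertical derivatives are horizontally Lipschitz, as in \cite{AC17,AC26}. We do not know whether this assumption can be removed, and it is inherited by the test functionals in (T). In Section~\ref{sec:ppde}, we have treated only bounded solutions, and nonlinearities which do not depend on $u$.

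It would also be of interest to extend Theorem~\ref{thm:main} to functionals of rough paths \cite{CGP}, whose vertical derivatives do not commute. The coefficients in Theorem~\ref{thm:stability} are frozen one at a time, which does not use commutativity. The filter of Proposition~\ref{prop:filter}, however, acts coordinate by coordinate and does not control the area. A substitute on nilpotent groups would be needed.

\end{document}
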